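# Conformal classes without constant Q-curvature on every closed manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that uniformization by Branson's Q-curvature fails on every closed manifold of even dimension $n\ge4$, including $S^4$: there is a conformal class in which the Q-curvature of every metric changes sign. For $n\geq 6$ the total Q-curvature can be prescribed arbitrarily. This answers questions of Gover and Malchiodi. For each order $4\le 2k<n$, every closed $n$-manifold carries an open set of metrics that are not conformal to a metric of constant Q-curvature. Finally, in the critical dimension, Gover's obstruction is the only one when the total Q-curvature is less than that of the sphere.

## 1. Introduction

Throughout, $M^n$ is closed and connected, metrics are smooth, $\Delta\ge0$, and $2\le k\le n/2$. Let $P_g=\Delta^k+\cdots$ be the formally self-adjoint GJMS operator [GJMS, GZ]. Let $Q_g$ be the associated Q-curvature, so that $P_g1=\frac{n-2k}{2}Q_g$. Conformal metrics of constant Q-curvature correspond to solutions of
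$$P_g\omega+Q_g=\lambda e^{n\omega}\quad(n=2k),\qquad\qquad P_g\phi=\lambda\phi^{\frac{n+2k}{n-2k}},\ \ \phi>0\quad(n>2k).$$

In the *critical case* $n=2k$, the space $\ker P_g$ is conformally invariant. So are
$$\kappa(g)=\int Q_g\,dv_g,\qquad \mathcal Q(u)=\int uQ_g\,dv_g\quad(u\in\ker P_g).$$
The round sphere has $\kappa=\Lambda:=(n-1)!\,|S^n|$.

### Previous results

In the critical case, after work of Chang–Yang [CY] and Brendle [Br], Djadli–Malchiodi [DM] and Ndiaye [N] proved existence whenever $\ker P_g=\mathbb R$ and $\kappa\notin\{\Lambda,2\Lambda,\dots\}$.

Gover [Go] observed that for $\kappa\neq0$, a nonzero $u\ge0$ in $\ker P_g$ with $\mathcal Q(u)=0$ would obstruct existence. His Question 1 asks whether this can occur. His Question 2, raised by Malchiodi [Ma], asks whether one can have $\kappa=0$ and $\mathcal Q\not\equiv0$. Fardoun–Regbaoui [FR] proved existence with nontrivial kernel when $P_g\ge0$, $\kappa<0$, and a condition on nodal domains holds. I know of no earlier example of nonexistence in the critical case.

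For $n>2k$, existence is known under positivity hypotheses; see [GM, HY, MN]. For $k=2$ and $n\ge5$, Hang [H] reports examples of conformal classes containing no metric with $Q>0$, $Q<0$ or $Q\equiv0$. They come from his reference [Z], which I know only through his description.

### New results

**Theorem A.** *Let $n=2k\ge4$. For every $M^n$ there is $\kappa_M\in(-\infty,\infty]$ with the following property. For every $\kappa<\kappa_M$ there are a metric $g$, with $\kappa(g)=\kappa$ and $\dim\ker P_g=2$, and strictly positive functions $u_\pm\in\ker P_g$ such that*
$$\mathcal Q(u_-)<0<\mathcal Q(u_+).$$
*Consequently the Q-curvature of every metric conformal to $g$ changes sign. If $n\ge6$, then $\kappa_M=\infty$. If $n=4$, then $\kappa_M$ is arbitrarily large for suitable $M$.*

A positive combination of $u_\pm$ is annihilated by $\mathcal Q$. So both of Gover's questions have the answer yes in every even dimension $n\geq4$. Moreover, there is no manifold on which the kernel hypothesis of [DM, N] can be dropped.

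**Theorem B.** *Let $n>2k\ge4$. Every $M^n$ carries a nonempty $C^{2k}$-open set of metrics that are not conformal to any metric of constant Q-curvature, although each is conformal to a metric with $Q<0$.*

This failure is stable, occurs on all manifolds and at all these orders, and is not caused by the sign obstruction described in [H].

**Theorem C.** *Let $n=2k$ and $0\ne\kappa(g)<\Lambda$. The following are equivalent.*

1. *The class $[g]$ contains a metric of constant Q-curvature.*
2. *No nonzero $u\ge0$ in $\ker P_g$ has $\mathcal Q(u)=0$.*
3. *Every smooth $f$ with $\kappa(g)f>0$ is the Q-curvature of a metric in $[g]$.*

No assumption is made on the spectrum of $P_g$. For $\kappa=0$, the Fredholm alternative gives the criterion $\mathcal Q\equiv0$. We do not settle the resonant case with trivial kernel.

The main tool is a high-frequency perturbation that, in the critical case, lowers $Q$ by a prescribed amount while hardly changing $P$. It is inspired by backreaction in general relativity [Bu] and by Lohkamp's deformations of scalar curvature [Lo]. Sections 2–7 prove Theorem A. Sections 8 and 9 prove Theorems B and C.

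## 2. A plane wave

We recall the ambient construction [FG1, FG2, FH]. Let $g_\rho$ be the Fefferman–Graham expansion of $g$. Primes denote $\partial_\rho$, and $[\,\cdot\,]_j$ is the coefficient of $\rho^j$. Put $\Psi=\frac12g_\rho^{-1}g_\rho'$ and $e^\ell=dv_{g_\rho}/dv_g$. Modulo $\rho^{k-1}$,
$$2\rho\Psi'+(2\rho\ell'-n+2)\Psi-\ell'I+g_\rho^{-1}\mathrm{Ric}(g_\rho)=0,\qquad \ell''+\operatorname{tr}\Psi^2=0.\tag{1}$$
These equations determine $g_\rho$ modulo $\rho^k$ and $\ell$ modulo $\rho^{k+1}$. In particular $[\ell]_1=R/(2n-2)$, where $R$ is the scalar curvature. Set
$$\mathcal DU=2\rho U''+(2\rho\ell'-2k+2)U'+\Delta_{g_\rho}U+\tfrac{n-2k}2\ell'U .$$
With $c_k=2^{k-1}(k-1)!^2$, we have
$$Pu=c_k[\mathcal DU]_{k-1},\qquad Q=c_k[\mathcal DY+\ell']_{k-1}.\tag{2}$$
Here $U|_{\rho=0}=u$ and $Y|_{\rho=0}=0$, and the extensions are chosen so that the bracketed expressions are $O(\rho^{k-1})$.

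Our model is the metric $g=\exp(2\eta\cos x_1\,H_0)$ on $\mathbb R^n$, where $H_0=\operatorname{diag}(0,1,-1,0,\dots,0)$. A bar denotes the mean in $x_1$.

**Lemma 1.** *In the model, $Q=O(\eta^2)$ and $\overline Q=-\gamma\eta^2+O(\eta^3)$ with $\gamma>0$.*

*If $n=2k$, then $Px_i=O(\eta^2)$. Moreover, the coefficients $p^{ij}$ of $\partial_i\partial_j$ in $P$ satisfy $\overline{p^{ij}}=-\eta^2B_0^{ij}+O(\eta^3)$, where $B_0$ is indefinite. For $n=4$, $B_0$ is a positive multiple of $\operatorname{diag}(1,1,1,-\frac12)$.*

*Proof.* By symmetry, $g_\rho=\operatorname{diag}(e^{2\beta_i})$ with $\beta_i=\beta_i(x_1,\rho)$. Linearizing (1) gives
$$\beta_i=\eta (H_0)_{ii}F(\rho)\cos x_1+O(\eta^2),\qquad F=\sum_{j<k}a_j\rho^j,\quad a_0=1,\quad a_j=\frac{a_{j-1}}{j(n-2j)}>0 .$$
We have $R=-2\eta^2\sin^2x_1$ and $\ell''=-2\eta^2F'^2\cos^2x_1+O(\eta^3)$. Hence $\ell=O(\eta^2)$ and
$$[\overline\ell]_j=-\sigma_j\eta^2+O(\eta^3),\qquad \sigma_j>0\quad(1\le j\le k).$$
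In (2) we therefore have $Y=O(\eta^2)$, and the mean of $[\mathcal DY]_{k-1}$ is $O(\eta^3)$. This proves the first statement, with $\gamma=kc_k\sigma_k$.

Now let $n=2k$. For any $Y(x_1,\rho)$ periodic in $x_1$,
$$\overline{e^\ell\,\mathcal DY}=2\rho^k\big(\rho^{1-k}\,\overline{e^\ell Y'}\big)',\tag{3}$$
and the right side has no $\rho^{k-1}$ term.

The extension of $x_i$ is $U_i=x_i+Z_i$, with $Z_i$ periodic and $O(\eta^2)$. Thus $Px_i=O(\eta^2)$. The extension of $x_i^2/2$ is $U_i^2/2+Y$ with $Y$ periodic. Reflections show that $p^{ij}$ is diagonal, and
$$p^{ii}=P(x_i^2/2)-x_iPx_i=c_k\big[\mathcal DY+2\rho U_i'^2-|dU_i|^2_{g_\rho}\big]_{k-1}.$$
The bracketed expression is $O(\rho^{k-1})$, so we may multiply it by $e^\ell$. Averaging and using (3) gives
$$-\overline{p^{ii}}=c_k\big[\,\overline{e^{\ell-2\beta_i}}\,\big]_{k-1}+O(\eta^3).$$

Write $\sigma=\sigma_{k-1}$ and work modulo $\eta^3$. For $i\ge2$, equation (1) reads $\mathcal D\beta_i=\ell'$, so (3) gives $[\overline{\beta_i}]_{k-1}=\frac12\sigma\eta^2$. Since $\ell=\sum\beta_i$, we get $[\overline{\beta_1}]_{k-1}=-\frac{n+1}2\sigma\eta^2$. With $\tau=[F^2]_{k-1}$, it follows that
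$$B_0=c_k\operatorname{diag}(n\sigma,\ \tau-2\sigma,\ \tau-2\sigma,\ -2\sigma,\dots,-2\sigma).$$
For $n=4$ we have $\sigma=\frac16$ and $\tau=1$. ∎

The sign of $\gamma$ agrees with the second variation results of [MØ, Mat].

## 3. Lowering the Q-curvature

A *wave* for $g$ consists of the following data on an open set $O\subset M$:

- a function $\theta$ without critical points;
- an orthonormal frame $(e_i)$ with $e_1=\nabla\theta/|d\theta|$;
- an amplitude $a\in C_c^\infty(O)$.

Let $H$ be the endomorphism with matrix $aH_0$ in this frame, and put
$$g[\eta,N]=g\exp\big(2\eta\cos(N\theta)H\big).$$
This metric has the same volume form as $g$.

By naturality and homogeneity, the coefficient of $\partial^\alpha$ in $P_{g[\eta,N]}$ is a polynomial in $N$ of degree at most $2k-|\alpha|$. Its coefficients are smooth in $(x,N\theta,\eta)$ and periodic in $N\theta$. The term linear in $\eta$ contains only the phases $e^{\pm iN\theta}$. The quadratic term contains only $1$ and $e^{\pm2iN\theta}$.

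In the term of degree $2k-|\alpha|$ in $N$, every derivative falls on the cosine. At each point, that term therefore agrees with the model of Section 2, with amplitude $\eta a$ and frequency $N|d\theta|$. The same statements hold for $Q$, with $\alpha=0$.

**Lemma 2.** *Let $g_N=g[N^{-k},N]$ and $V=\gamma a^2|d\theta|^{2k}$. For $1<q<\infty$, as $N\to\infty$,*
$$Q_{g_N}\to Q_g-V\ \text{ in }W^{-k,q},\qquad P_{g_N}\to P_g-\tfrac{n-2k}2V\ \text{ in the operator norm }W^{k,q}\to W^{-k,q}.$$
*The convergence is uniform over compact smooth families of data.*

*Proof.* For $c\in C_c^\infty(O)$ and $j\neq0$, integration by parts gives $\|ce^{ijN\theta}\|_{W^{-k,q}}=O(N^{-k})$.

By Lemma 1, the part of $Q_{g_N}$ linear in $\eta$ has no top-degree term. It is thus a sum of terms $N^mce^{\pm iN\theta}$ with $m\le k-1$, and it tends to zero. The quadratic part is $-V$, plus terms $ce^{\pm2iN\theta}$, plus $O(N^{-1})$. The remainder is $O(N^{-k})$. This proves the first limit.

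Let $D_N=P_{g_N}-P_g+\frac{n-2k}2V$. The same count shows that $D_Nu\to0$ in $W^{-k,q}$ for each smooth $u$.

The coefficient of $\partial^\alpha$ in $D_N$ is a sum of terms $N^mce^{\pm iN\theta}$ with $m\le k-|\alpha|$, and a remainder whose $j$th derivatives are $O(N^{j-|\alpha|})$. Consider the corresponding terms of $\langle D_Nu,v\rangle$. If $|\alpha|\ge k$, move $|\alpha|-k$ derivatives off $u$. If $|\alpha|<k$, remove each positive power of $N$ by integrating the exponential by parts. This gives
$$|\langle D_Nu,v\rangle|\le C\big(N^{-1}\|u\|_{k,q}\|v\|_{k,q'}+\|u\|_{k,q}\|v\|_{k-1,q'}+\|u\|_{k-1,q}\|v\|_{k,q'}\big).$$
In particular $D_N$ is uniformly bounded, so it tends to zero strongly.

Suppose $u_N\rightharpoonup u$ in $W^{k,q}$ and $v_N\rightharpoonup v$ in $W^{k,q'}$. The estimate and Rellich's theorem give $\langle D_N(u_N-u),v_N-v\rangle\to0$. Strong convergence and the symmetry of $D_N$ then give $\langle D_Nu_N,v_N\rangle\to0$. This proves norm convergence. The argument also applies along convergent sequences of data, which gives uniformity. ∎

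## 4. Perturbing the kernel

In Sections 4–7, $n=2k$. Put $d(g)=\dim\ker P_g-1$, and call $g$ *nondegenerate* if $d(g)=0$. The *index* of $g$ is the number of negative eigenvalues of $P_g$.

A **wall** is a real-analytic path of metrics $(g_s)_{|s|\le1}$, with fixed volume form, such that

- $d(g_0)=1$, and $d(g_s)=0$ for $s\ne0$;
- $g_{-1}$ and $g_1$ have different indices.

An analytic path with nondegenerate endpoints has only finitely many degenerate points. So if its volume form is fixed, $d\le1$ along it, and its endpoints have different indices, then it contains a wall.

Fix $g$, and let $K=\{u\in\ker P_g:\int u=0\}$. Let $g'$ be close to $g$, with the same volume form. Split the functions of mean zero as $K\oplus K^\perp$, and let $A(g')$ be the Schur complement of the invertible $K^\perp$ block of $P_{g'}$. This is a quadratic form on $K$. Its nullity is $d(g')$, and its index is $\operatorname{ind}g'-\operatorname{ind}g$.

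Let $\mathcal K$ be the closed convex cone of quadratic forms on $K$ generated by
$$u\mapsto B(du(x),du(x)),$$
where $x\in M$ and $B$ has matrix $B_0$ in some orthonormal frame at $x$.

**Lemma 3.** *Let $S_0,S_1\in\mathcal K$, $\varepsilon>0$ and $o\in M$. There are $c>0$ and an analytic path $(g_s)_{0\le s\le\pi/2}$ with fixed volume form, arbitrarily $C^\infty$-close to $g$ and equal to $g$ near $o$, such that*
$$\big|cA(g_s)-\cos^2\!s\;S_0-\sin^2\!s\;S_1\big|<\varepsilon .$$

*Proof.* For a wave, expand $P_{g[\eta,N]}=P_g+\eta P_1+\eta^2P_2+\cdots$. Let $u\in K$.

By nonstationary phase, $\langle P_1u,u\rangle=O(N^{-\infty})$. We have $P1=0$, and $Px_i=O(\eta^2)$ in the model. So $P_1u$ is a sum of terms $N^jce^{\pm iN\theta}$ with $j\le2k-2$, and $\|P_1u\|_{H^{-k}}=O(N^{k-2})$. The off-diagonal blocks therefore contribute $O(N^{2k-4})$ to the $\eta^2$ coefficient of $A$.

Write the nonoscillating part of $P_2$ as $\sum N^jL_j$. Each $L_j$ is real, formally self-adjoint, of order at most $2k-j$, and kills constants. Hence $L_{2k}=L_{2k-1}=0$, and $L_{2k-2}$ is determined by its principal symbol, which Lemma 1 provides. Take $\eta=N^{-m}$ with $m$ large and fixed. As $N\to\infty$,
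$$\eta^{-2}N^{2-2k}A(g[\eta,N])(u)\longrightarrow\int a^2|d\theta|^{2k-2}B(du,du).$$

Approximate $S_0$ and $S_1$ by finite positive combinations of generators, at distinct points other than $o$. Approximate these in turn by integrals as above, with amplitudes $a_0,a_1$ supported in disjoint unions of small balls. Now use $a=a_0\cos s+a_1\sin s$. ∎

**Proposition 4.** *The following perturbations can be taken arbitrarily $C^\infty$-small, and trivial near a given point.*

(a) *Every metric can be perturbed to a nondegenerate one.*

(b) *Every degenerate metric can be perturbed to a wall.*

(c) *Let $n=4$ and $0\ne u\in K$. Suppose that every $v\in K$ with $du\wedge dv\equiv0$ is a multiple of $u$. Then the wall can be chosen to have a kernel function arbitrarily close to $u$.*

*Proof.* (a) Since $B_0$ is indefinite, elements of $\mathcal K$ take both signs on each nonzero $u\in K$. Let $\mathcal L$ be the span of $\mathcal K$.

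On any subspace $K'\subset K$, some element of $\mathcal L$ is nondegenerate. Indeed, take one whose restriction has maximal rank. If $u\neq0$ lay in its radical, adding a small form that is nonzero on $u$ would increase the rank. Taking $K'=K$, we see that nondegenerate forms are dense in $\mathcal K$. Now apply Lemma 3.

(b) We first show that $\mathcal K$ contains nondegenerate forms $S_0,S_1$ with different indices.

If $\operatorname{tr}B_0\ne0$, averaging over frames and points gives a definite form in $\mathcal K$. Some other nondegenerate element takes the opposite sign on some vector.

If $\operatorname{tr}B_0=0$, the rotations of $B_0$ average to zero and span the trace-free tensors. They therefore generate that space as a cone, and $\mathcal K=\mathcal L$. Choose $x$ at which $E=\{du(x):u\in K\}$ is nonzero. Choose a unit covector $e$, orthogonal to $E$ if $E\ne T_x^*M$. Then $I-n\,e\otimes e$ induces a form $S\in\mathcal K$ of nonzero signature. Choose $S'\in\mathcal L$ nondegenerate on the radical of $S$. For small $\varepsilon>0$, the forms $\pm S+\varepsilon S'$ are as required.

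If $d(g)=1$, Lemma 3 now gives a wall.

Suppose $d(g)\ge2$. Then $\dim\mathcal L\ge2$. Otherwise $\mathcal L$ would be spanned by a definite form, whereas it contains a nonzero form $u\mapsto du(e)\,du(e')$ with $e\perp e'$, which is not definite. So we may take $S_0,S_1$ linearly independent. Along the path of Lemma 3, $A$ then never vanishes, but its index changes. The path thus contains a metric with $1\le d<d(g)$, and we conclude by induction.

(c) By Lemma 1 and averaging, the rotations of $B_0$ generate $I-c\,e\otimes e$ for every unit $e$ and $0\le c\le\frac32$. So for $c$ near $1$, $\mathcal K$ contains
$$S^c(v)=\int\big(|du|^2|dv|^2-c\langle du,dv\rangle^2\big).$$
The form $S^1$ is nonnegative with radical $\mathbb Ru$. For small $\delta>0$, the forms $S^{1-\delta}$ and $S^{1+\delta}$ are nondegenerate, with indices $0$ and $1$. Apply Lemma 3 to them. ∎

## 5. From a wall to a counterexample

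Call a kernel function $u$ *normalized* if $\min u=0$ and $\max u=1$.

**Proposition 5.** *Let $(g_s)$ be a wall, and suppose that a normalized $u\in\ker P_{g_0}$ has $\mathcal Q(u)>0$. Then the conclusion of Theorem A holds for every $\kappa<\min\{\kappa(g_0),\mathcal Q(u)\}$.*

*Proof.* Put $m=\kappa(g_0)-\kappa>0$. Choose a smooth family of waves for $g_s$ whose function $V$ is independent of $s$, with $\int V=1$. Take its support so close to a zero of $u$ that
$$b:=\mathcal Q(u)-m\int uV>\max\{\kappa,0\}.$$
Multiply the amplitude by $\sqrt t$, and let $g_{s,t,N}$ be the metrics of Lemma 2.

For small $s$, the operator $P_{g_s}$ on functions of mean zero has one simple eigenvalue $\lambda(s)$ near zero. It changes sign at $s=0$. Since $n=2k$, Lemma 2 gives $P_{g_{s,t,N}}\to P_{g_s}$. So there is a corresponding simple eigenvalue $\lambda_N(s,t)$, continuous in $(s,t)$, and
$$\big(\lambda_N(s,t),\ \kappa(g_{s,t,N})-\kappa\big)\longrightarrow\big(\lambda(s),\ \kappa(g_s)-t-\kappa\big)$$
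uniformly near $(0,m)$. The limit map has an isolated zero of degree $\pm1$ there. Hence, for large $N$, the left side vanishes at points $(s_N,t_N)\to(0,m)$.

The resulting metrics have total Q-curvature $\kappa$. By convergence of the resolvents, their kernels are spanned by $1$ and functions $u_N\to u$ in $W^{k,q}$. Taking $q>2$ gives uniform convergence. Lemma 2 also gives $\mathcal Q(u_N)\to b$, where $\mathcal Q$ is computed in the new metrics. For small $\delta>0$ and large $N$, take
$$u_+=u_N+\delta,\qquad u_-=1+\delta-u_N.\qquad∎$$

## 6. Proof of Theorem A for $n\ge6$

It suffices to find degenerate metrics on $M$ with arbitrarily large total Q-curvature. Proposition 4(b) then gives walls with the same property. If $u$ is normalized, so is $1-u$, and one of the two has $\mathcal Q\ge\kappa(g_0)/2$. So Proposition 5 applies to every $\kappa$.

Define a domain $\Omega\subset\mathbb R^{n-2}$ by $\Omega=D^4$ if $n=6$, and $\Omega\cong S^2\times D^{n-4}$ if $n\ge8$. Give $X_1=\partial\Omega$, which is $S^3$ or $S^2\times S^{n-5}$, its standard Einstein metric with Einstein constant $n-4$. Let $X_2$ be a closed hyperbolic 3-manifold that fibers over the circle [J], with orientable fiber $\Sigma$ and monodromy $\varphi$.

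**Lemma 6.** *The manifold $X=X_1\times X_2$ has a metric with positive total Q-curvature and positive index.*

*Proof.* For the product metric,
$$g_\rho=(1+\rho/2)^2g_{X_1}+(1-\rho/2)^2g_{X_2}$$
solves (1) exactly; compare [GL, CM]. By (2), $Q$ is a constant, and $P=\Phi(\Delta_{X_1})$ on functions on $X_1$. Both the constant and the polynomial $\Phi$ depend only on $n$.

We compute them on $S^{n-3}\times\mathbb H^3$. This is $\mathbb R^2\times(\mathbb R^{n-2}\setminus0)$ with the metric $|y|^{-2}g_{\rm Eucl}$, where $y\in\mathbb R^{n-2}$. Applying the Euclidean $\Delta^k$ to $\log|y|$ and to spherical harmonics in $y/|y|$ gives
$$Q=0,\qquad \Phi(\mu)=\prod_{j=0}^{k-1}\big(\mu+2j(n-4-2j)\big).$$
Thus $\Phi(\mu)<0$ for $0<\mu<2n-4$. The Laplacian of $X_1$ has the eigenvalue $3$ if $n=6$, and $2n-8$ if $n\geq8$. So the index is positive, and this persists under small perturbations. It remains to make $\kappa$ positive by a small perturbation.

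By Graham–Hirachi [GH], the gradient of $\kappa$ is a nonzero dimensional constant times the obstruction tensor. Up to another such constant, that tensor is the trace-free part of the $\rho^{k-1}$ coefficient in the first equation of (1). In particular, the product metric is a critical point of $\kappa$.

*Case $n=6$.* On a product of three-dimensional space forms of curvatures $x$ and $y$, $Q$ is a symmetric homogeneous cubic in $(x,y)$. By the above, it vanishes together with its differential at $(1,-1)$. Hence $Q=c(x+y)^3$. Positive Einstein metrics have $Q>0$, so $c>0$. Slightly shrinking $X_1$ makes $Q$ positive.

*Case $n\ge8$.* Let $h$ be the symmetric product of nonzero Killing 1-forms on the two factors of $X_1$. It is trace-free and divergence-free, and its Lichnerowicz Laplacian is $\Delta_Lh=4(n-4)h$. Thus
$$(\Delta_L-2(n-4))h=\mu h,\qquad\mu=2n-8.$$
In $g_\rho$, replace $g_{X_1}$ by $g_{X_1}+2\eta F(\rho)h$, where $F(0)=1$. The linearization of the first expression in (1) is
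$$\big(2\rho F''+(2\rho\ell'-n+2)F'+\mu(1+\rho/2)^{-2}F\big)h .$$
The operator acting on $F$ is exactly $\mathcal D$ on the $\mu$-eigenspace of $\Delta_{X_1}$. By (2), the second variation of $\kappa$ is therefore $c'\Phi(\mu)\int|h|^2$, where $c'$ depends only on $n$.

The same calculation on the flat torus, with $h=\cos x_1\,H_0$, gives $c'\int|h|^2$. So $c'<0$ by Lemma 1. Since $\Phi(2n-8)<0$, the second variation on $X$ is positive. ∎

We now transplant this metric to $M$. Lift it to the cyclic cover $\widetilde X=\Sigma\times X_1\times\mathbb R$, whose deck group is generated by $(z,y,t)\mapsto(\varphi z,y,t+1)$.

Since $\Sigma\times\mathbb R^{n-2}$ embeds in $\mathbb R^n$, we can embed $C=\Sigma\times\Omega$ in $M$. Fix metrics on $M\setminus\operatorname{int}C$ and on $C$ that agree, on collars, with the metric of $\widetilde X$ on the two sides of $t=0$. Form
$$M_m=(M\setminus\operatorname{int}C)\ \cup\ \widetilde X|_{0\le t\le m}\ \cup\ C,$$
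attaching $C$ by the $m$th deck transformation. The map $\varphi\times\mathrm{id}$ extends over $C$, so $M_m$ is diffeomorphic to $M$. Its metric $g_m$ satisfies
$$\kappa(g_m)=m\,\kappa(X)+O(1).$$

Take $f$ on $X$ with $\int fPf<0$. Its lift, cut off after sufficiently many periods, still has negative energy, because the cutoff error is bounded. Disjoint translates of this function show that $\operatorname{ind}g_m\to\infty$.

Finally, $C$ and $\widetilde X|_{0\le t\le1}\cup C$ are diffeomorphic by a map that is the identity near the boundary. Interpolate linearly between their metrics. This joins $g_m$ to an isometric copy of $g_{m+1}$, and along the path $\kappa$ varies by an amount independent of $m$. For infinitely many $m$ the index changes, so the path contains a degenerate metric. These degenerate metrics have $\kappa\to\infty$. ∎

## 7. Proof of Theorem A for $n=4$

Here $\kappa\le8\pi^2\chi(M)$, so a different construction is needed. We have $6Q=\Delta R+R^2-3|\mathrm{Ric}|^2$ and
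$$E(v):=\int vPv=\int(\Delta v)^2+(\tfrac23Rg-2\mathrm{Ric})(dv,dv)=\int|\nabla^2v|^2+(\tfrac23Rg-\mathrm{Ric})(dv,dv).\tag{4}$$

If $g$ is conformally flat near a point $o$, a conformal change makes a punctured neighborhood of $o$ into a cylinder $[0,\infty)\times S^3$, on which $Q=0$. Call the new metric $\hat g$. Since $\Delta^2\log(1/|x|)=8\pi^2\delta_0$,
$$\mathcal Q(v)=\int vQ_{\hat g}\,dv_{\hat g}+8\pi^2v(o)\qquad(v\in\ker P_g).\tag{5}$$
With several punctures there is one such term for each.

**Lemma 7.** *There are walls on $S^4$, independent of $s$ and conformally flat near a point, for which a normalized kernel function has arbitrarily large $\mathcal Q(u)$.*

*Proof.* Let $\vartheta_i$ be the standard left-invariant coframe of the unit $S^3$, and let $f(t)$ be even and compactly supported. The metric
$$dt^2+e^{-2f}(\vartheta_1^2+\vartheta_2^2)+e^{4f}\vartheta_3^2$$
on $\mathbb R\times S^3$ compactifies conformally to $S^4$. Its volume form does not depend on $f$. Its Ricci eigenvalues are
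$$-6f'^2,\qquad 4e^{2f}-2e^{8f}+f''\ \ (\text{twice}),\qquad 2e^{8f}-2f''.$$
Hence, for $u=u(t)$ and bounded $f$,
$$Pu=(u'''-\mathcal Vu')',\qquad \mathcal V=\tfrac23(8e^{2f}-2e^{8f})+8f'^2,$$
$$Q=(f'^2)''-3f''^2-12f'^4+O(1+f'^2+|f''|).$$

The sharp constant in Hardy's inequality $\int_0^\infty t^2F'^2\ge\frac14\int_0^\infty F^2$ is less than $\frac23$. So there is an even $\chi\in C_c^\infty(-1,1)$ with
$$c_0:=\int\big(\chi'^2-\tfrac32t^2\chi''^2\big)\,dt>0.$$
Fix an even $f_0\in C_c^\infty(\{|t|>1\})$ that equals $1$ on a long interval. Take the interval so long that, for $f=f_0$, the operator $-\partial_t^2+\mathcal V$ is negative on some function supported in $(1,\infty)$. Given $b>0$, put
$$f=rf_0+\sqrt{b\delta}\,\chi(t/\delta),\qquad 0\le r\le1,$$
with $\delta$ small depending on $b$.

The Dirichlet operator $-\partial_t^2+\mathcal V$ on $(0,\infty)$ has essential spectrum $[4,\infty)$. It is positive for $r=0$ and has negative spectrum for $r=1$. Choose $r$ for which its lowest eigenvalue is zero. Let $w>0$ be the eigenfunction with $w'(0)=1$. For large $t$ it is a multiple of $e^{-2t}$. Therefore
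$$u(t)=\int_0^{|t|}w$$
is smooth on $S^4$, lies in $\ker P$, and has minimum $0$.

Fix $b$ and let $\delta\to0$. Since $\int_0^\delta t|\mathcal V|\,dt=O(\delta)$, on $|t|\le\delta$ we have $u''=1+O(\delta)$ and $u=\frac12t^2(1+O(\delta))$. Consequently
$$\int_{-\delta}^{\delta}uQ\,dt=\int_{-\delta}^\delta\big(u''f'^2-3uf''^2\big)\,dt+o(1)=bc_0+o(1).$$
On $|t|\ge\delta$ we have $f=rf_0$. So $\max u$ and all the other contributions to (5) are bounded independently of $b$. Thus $\mathcal Q(u)/\max u$ can be made arbitrarily large.

Suppose $v\in\ker P$ and $du\wedge dv\equiv0$. Then $v=v(t)$, and $v'$ is a decaying solution of $w''=\mathcal Vw$. Hence $v$ is a linear combination of $1$ and $u$. Proposition 4(c) completes the proof. ∎

**Lemma 8.** *Let $(g_s)$ be a wall as in Lemma 7, conformally flat near $o$, with normalized kernel function $u$. Let $(M^4,g')$ be nondegenerate and conformally flat near a point. Then $S^4\#M$ has walls with normalized kernel functions for which $\kappa$ and $\mathcal Q$ are arbitrarily close to*
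$$\kappa(g_0)+\kappa(g')-16\pi^2\qquad\text{and}\qquad\mathcal Q(u)+\big(\kappa(g')-16\pi^2\big)u(o).$$

*Proof.* Make both punctures cylindrical, and join the two compact cores by a neck $[-L,L]\times S^3$. On the cylinder, $\frac23Rg-\mathrm{Ric}\ge2g$. By (4), for a large fixed $C$,
$$\|v\|_*^2=E(v)+C\int_{\rm cores}|dv|^2$$
is equivalent to $\|dv\|_{H^1}^2$, uniformly in $L$ and $s$.

On each punctured summand, the corresponding Hilbert space modulo constants is $H^2/\mathbb R$ of the compact summand. Indeed, functions constant near the puncture are dense in both spaces. On such functions both norms are equivalent to $\|\cdot\|_*$, by (4) and the conformal invariance of $E$.

Let $L\to\infty$ with $s$ converging, and consider subspaces of a fixed dimension, modulo constants, on which $E\le0$. Their unit vectors satisfy $C\int_{\rm cores}|dv|^2\ge1$. Take weak limits of orthonormal bases. By Rellich's theorem and lower semicontinuity, we obtain a space of pairs $(v_1,v_2)$ of the same dimension, on which $E(v_1)+E(v_2)\le0$.

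Conversely, functions constant near a puncture extend to the connected sum with the same energy. Using them as test functions shows also that limits of kernel elements are pairs of kernel elements. Hence, for large $L$:

- at $s=\pm1$ the glued metric is nondegenerate, and its index is the sum of the two indices;
- $d\le1$ for all $s$.

So the glued path contains a wall. Its degenerate parameter tends to $0$. After scaling and adding constants, its kernel function $v_L$ converges locally smoothly to $u$ on the first summand, and to a constant on the second.

It remains to control $v_L$ on the neck. Let $I(T)$ be the integral of $|\nabla^2v_L|^2+|dv_L|^2$ over $|t|\le L-T$. Test $Pv_L=0$ with the function that equals $v_L$ on $|t|\le L-T-1$ and is cut off, across each adjacent unit annulus, to the mean of $v_L$ on that annulus. Poincaré's inequality gives
$$I(T+1)\le C\big(I(T)-I(T+1)\big).$$
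Thus $I(T)\le Ce^{-cT}$. By interior estimates, the oscillation of $v_L$ on $|t|\le L-T$ decays exponentially in $T$, uniformly in $L$.

The constant on the second summand is therefore $u(o)$, and the range of $v_L$ converges to $[0,1]$. Formula (5) gives the stated limits. ∎

Now let $M^4$ be arbitrary. By Proposition 4(a), it has a nondegenerate metric $g'$ that is flat near a point. Choose a wall in Lemma 7 with $\mathcal Q(u)>|\kappa(g')-16\pi^2|$. Lemma 8 and Proposition 5 prove Theorem A on $M\cong S^4\#M$.

To make $\kappa_M$ large, fix one wall with $\mathcal Q(u)>0$. Let $M$ be hyperbolic with large Euler characteristic, and obtain $g'$ from the hyperbolic metric by Proposition 4(a). Then $\kappa(g')$ is close to $8\pi^2\chi(M)$, so the glued wall has arbitrarily large $\kappa$. Conclude as at the start of Section 6. ∎

## 8. Proof of Theorem B

Let $n>2k\geq4$ and $p=\frac{n+2k}{n-2k}$. Consider equations $L\phi+\lambda\phi^p=0$, where $L=\Delta^k+\cdots$ is smooth and formally self-adjoint. In this section, *solution* means a nonnegative weak solution in $H^k_{\rm loc}$. We use two facts.

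**(R)** *Solutions are $C^{2k}$. Solutions of a fixed equation that tend to zero in $H^k_{\rm loc}$ tend to zero locally uniformly.*

This is the standard critical bootstrap; see for example [Maz]. The potential $\phi^{p-1}$ is small in $L^{n/2k}$ on small balls, so it is absorbed in the local $W^{k,q}$ estimates for some $q>2$. After that the iteration is subcritical.

**(U)** *On a connected domain, a solution that vanishes on an open set vanishes identically.*

Otherwise there is a small open ball $B_r(x)$ disjoint from $\operatorname{supp}\phi$ whose boundary meets $\operatorname{supp}\phi$. Let $\psi=((r+\varepsilon)^2-\operatorname{dist}(x,\cdot)^2)_+^m$ with $m>2k$. On $\operatorname{supp}\phi$ we have $(-1)^kL\psi\ge c\varepsilon^{-2k}\psi$ for small $\varepsilon$. Testing the equation with $\psi$ gives $\int\phi\psi=0$, a contradiction.

Let $Z=T^{n-1}\times\mathbb R$ be a flat cylinder containing a Euclidean unit ball, and let $Z_T=\{|t|<T\}$.

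**Lemma 9.** *There are $T$ and a nonzero $W\ge0$ in $C_c^\infty(Z_T)$ such that the only solution on $Z_T$ of*
$$\Delta^k\phi+\phi^p=W\phi\tag{6}$$
*is zero.*

*Proof.* **Step 1.** We choose $W$, together with a nonzero $\psi\in C_c^{2k}(Z)$ and $c>0$, so that
$$(\Delta^k-W)\psi\ge c|\psi|.\tag{7}$$
Fix $m>2k$.

*For odd $k$,* let $W=W(t)\geq0$ be supported in $[-\delta,\delta]$, with $W(0)>0$ and $\int W\,dt=1$. The number $\delta$ is fixed in Step 3. Let $\sigma(t)$ be a smoothing of $|t|$, altered only on a compact subset of $\{W>0\}$. Then $\psi=-(1-\sigma/R)_+^m$ satisfies (7) for large $R$.

*For even $k$,* let $\psi_0=(1-|x|^2)_+^m$ on the unit ball $B$. Near $\partial B$ we have $\Delta^k\psi_0\ge c\psi_0$. Choose $0\le f\in C_c^\infty(B)$ with $\Delta^k\psi_0+f>0$ in $B$, and choose $\chi\in C_c^\infty(B)$ equal to $1$ near $\operatorname{supp}f$. Let $\Gamma=c_{n,k}|x|^{2k-n}>0$ be the fundamental solution of $\Delta^k$.

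Approximate $f$ weakly by a finite positive combination $\nu$ of point masses in $\operatorname{supp}f$, and let $\nu_\varepsilon$ be its mollification. Put
$$\psi=\psi_0+\chi\cdot\big(\Gamma*(f-\nu_\varepsilon)\big).$$
Then $\Delta^k\psi+\nu_\varepsilon=\Delta^k\psi_0+f+e$, where $e$ is supported in $\operatorname{supp}d\chi$. For a good enough approximation $\nu$, the error $e$ is so small that this sum is positive in $B$ for all small $\varepsilon$.

Since $\Gamma$ is unbounded at the origin, $\psi<0$ on $\operatorname{supp}\nu_\varepsilon$ once $\varepsilon$ is small. Then $W=-\nu_\varepsilon/\psi$ is smooth and nonnegative, and (7) holds.

**Step 2: local bounds.** Let $\zeta(t)$ be a cutoff function and let $m$ be large. Testing (6) with $\zeta^{2m}\phi$ and interpolating the intermediate derivatives gives
$$\|\zeta^m\phi\|_{H^k}^2+\int\zeta^{2m}\phi^{p+1}\le C\int\zeta^{2m-2k}\phi^2.\tag{8}$$
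For odd $k$, the constant is independent of $\delta$. This follows from the trace inequality $\int Wv^2\le\varepsilon\|v\|_{H^1}^2+C_\varepsilon\|v\|_{L^2}^2$.

Young's inequality in (8) gives the first bound below. The second follows from (8), Sobolev's inequality, and interpolation of $L^2$ between $L^1$ and $L^{p+1}$:
$$\|\zeta^m\phi\|_{H^k}\le C,\qquad\|\zeta^m\phi\|_{L^{p+1}}\le C\|\phi\|_{L^1(\operatorname{supp}\zeta)}.\tag{9}$$

**Step 3: every solution on all of $Z$ is zero.** Let $y(t)$ and $F(t)$ be the averages of $\phi$ and $\phi^p$ over the torus. Then $F\ge y^p$, and $y$ is bounded by (9).

Beyond the support of $W$ we have $y^{(2k)}=(-1)^{k+1}F$. So $y^{(2k-1)},\dots,y'$ are successively monotone and tend to zero. In particular $F$ is integrable, which forces $y\to0$. Hence, for large $t$,
$$y(t)=(-1)^{k+1}\int_t^\infty\frac{(s-t)^{2k-1}}{(2k-1)!}F(s)\,ds,$$
and similarly at $-\infty$.

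For even $k$, this forces $y=0$ for large $t$, and (U) applies.

For odd $k$, integrate the equation $y^{(2k)}=F-Wy$ against $1$ and $t^2$. The boundary terms vanish by the formula above. Since $2k>2$,
$$\int t^2F=\int t^2Wy\le\delta^2\int Wy=\delta^2\int F.$$
By Chebyshev's inequality, Hölder's inequality and (9),
$$\tfrac34\int_Z\phi^p\le\int_{|t|\le2\delta}\phi^p\le C\delta^{1/(p+1)}\int_Z\phi^p.$$
We fix $\delta$ so small that this forces $\phi=0$.

**Step 4.** Suppose there were nonzero solutions $\phi_j$ on $Z_j$ with $j\to\infty$. By (9) and Step 3, they tend to zero in $L^2_{\rm loc}$. By (8) and (R), they tend to zero locally uniformly. For large $j$, inequality (7) gives
$$0=\int\phi_j\big((\Delta^k-W)\psi+\phi_j^{p-1}\psi\big)\ge\frac c2\int\phi_j|\psi|.$$
This contradicts (U). ∎

*Proof of Theorem B.* The cylinder $Z$ embeds smoothly in $\mathbb R^n$. So $M$ has a metric $g$ containing $Z_{T+1}$ isometrically. Choose a smooth $V\ge\max\{0,P_g1\}$ that equals $W$ on $Z_T$. Then $L_0=P_g-V$ has the following property:

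$(*)$ *For every $\lambda\ge0$, the only solution of $L_0\phi+\lambda\phi^p=0$ on $M$ is zero.*

For $\lambda>0$, this follows from scaling, Lemma 9 and (U). For $\lambda=0$, testing with $1$ shows that $\phi=0$ where $W>0$, and (U) applies.

Property $(*)$ holds for all operators near $L_0$ in the norm $H^k\to H^{-k}$. Otherwise take $L_j\to L_0$ and solutions with $\|\phi_j\|_{L^2}=1$. Gårding's inequality bounds $\|\phi_j\|_{H^k}^2+\lambda_j\int\phi_j^{p+1}$, and hence also $\lambda_j$. A weak limit then contradicts $(*)$.

Choose a small $\varepsilon>0$ such that $L_1=L_0-\varepsilon$ lies in this neighborhood and is invertible. Note that $L_11<0$. The function $V+\varepsilon$ is a finite sum of squares of smooth functions supported in coordinate balls. Successive applications of Lemma 2 therefore give a metric $g'$ with $P_{g'}$ arbitrarily close to $L_1$, both for $q=2$ and for some $q>n$.

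Then $P_{g'}$ has property $(*)$. Also, the smooth function $\chi=P_{g'}^{-1}(L_11)$ is uniformly close to $1$, so
$$\chi>0,\qquad P_{g'}\chi<0.$$
These properties persist under $C^{2k}$-small changes of $g'$.

The metric $\chi^{4/(n-2k)}g'$ has $Q<0$. If $P_{g'}\phi=\lambda\phi^p$ with $\phi>0$, testing with $\chi$ gives $\lambda<0$, which $(*)$ excludes. ∎

## 9. Proof of Theorem C

The implications $3\Rightarrow1\Rightarrow2$ are immediate; the second is Gover's observation. Assume 2. Write $\kappa=\kappa(g)$, and let $K$ be the space of kernel functions of mean zero.

The nonzero nonnegative kernel functions form a convex set containing $1$, so $\mathcal Q/\kappa$ is positive on all of them. Apply this to $\max u-u$. By homogeneity and compactness,
$$\max u-\mathcal Q(u)/\kappa\ge c\|u\|\qquad(u\in K).$$
The relevance of this quantity was suggested by Malchiodi [Ma].

For $v\in C^0(M)$, consider the function on $K$ given by
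$$J_v(u)=\frac1n\log\int|f|e^{n(u+v)}-\frac{\mathcal Q(u)}\kappa .$$
It is strictly convex, and $J_v(u)\ge\frac c2\|u\|-\|v\|_\infty-C$. Its minimizer $u(v)$ therefore depends continuously on $v$ and satisfies
$$\|u(v)\|\le C(1+\|v\|_\infty).$$

Let $m_v$ be the probability density proportional to $|f|e^{n(u(v)+v)}$. The Euler–Lagrange equation says that $\kappa m_v-Q_g\perp\ker P_g$. Hence
$$T(v)=P_g^{-1}(\kappa m_v-Q_g)$$
defines a compact map of $C^0(M)$. At a fixed point, $\omega=u(v)+v$ is smooth, and after adding a constant it solves $P_g\omega+Q_g=fe^{n\omega}$. By Schaefer's theorem, it suffices to bound the solutions of $v=\tau T(v)$ with $0\le\tau\le1$.

The generalized inverse $P_g^{-1}$ is a classical pseudodifferential operator with principal symbol $|\xi|^{-n}$. Writing $d$ for the distance, its kernel satisfies
$$|G|\le C(1+|\log d|),\qquad \nabla_xG=-\tfrac2\Lambda\nabla_x\log d+o(1/d).$$
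Put $D=\max m_v$. Splitting the Green integrals at radius $D^{-1/n}$ gives
$$\|v\|_\infty+\|u(v)\|_{C^1}\le C\log(2+D),\qquad|\nabla v|\le CD^{1/n}.$$
So it suffices to bound $D$.

Suppose that $D\to\infty$ along a sequence, with $\tau$ converging. Rescale $m_v/D$ about a maximum point, at scale $D^{-1/n}$. The logarithms of the rescaled functions are uniformly Lipschitz, and the rescaled gradients of $u(v)$ and $\log|f|$ tend to zero. A subsequence converges locally uniformly to a positive function $m$ on $\mathbb R^n$, with $0<a:=\int m\le1$ and
$$\nabla\log m(z)=-\frac{2n\tau\kappa}\Lambda\int\frac{z-y}{|z-y|^2}\,m(y)\,dy.$$
In passing to this limit, the mass at rescaled distance greater than $R$ contributes $O(1/R)$.

Multiply by $mX$, where $X$ is a compactly supported vector field, integrate, and symmetrize:
$$\int m\operatorname{div}X=\frac{n\tau\kappa}\Lambda\iint\frac{(X(z)-X(y))\cdot(z-y)}{|z-y|^2}\,m(z)m(y)\,dz\,dy.$$
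Take $X=z\chi(z/R)$, where $\chi$ is a cutoff equal to $1$ near the origin. These fields are uniformly Lipschitz, so we may let $R\to\infty$. We obtain $\tau\kappa a=\Lambda$, which is impossible because $\kappa<\Lambda$. ∎

## References

[Br] S. Brendle, Global existence and convergence for a higher order flow in conformal geometry, *Ann. of Math.* 158 (2003).

[Bu] G. Burnett, The high-frequency limit in general relativity, *J. Math. Phys.* 30 (1989).

[CM] J. Case, A. Malchiodi, A factorization of the GJMS operators of special Einstein products and applications, *J. London Math. Soc.* (2024).

[CY] S.-Y. A. Chang, P. Yang, Extremal metrics of zeta function determinants on 4-manifolds, *Ann. of Math.* 142 (1995).

[DM] Z. Djadli, A. Malchiodi, Existence of conformal metrics with constant Q-curvature, *Ann. of Math.* 168 (2008).

[FG1] C. Fefferman, C. R. Graham, *The Ambient Metric*, Princeton University Press, 2012.

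[FG2] C. Fefferman, C. R. Graham, Juhl's formulae for GJMS operators and Q-curvatures, *J. Amer. Math. Soc.* 26 (2013).

[FH] C. Fefferman, K. Hirachi, Ambient metric construction of Q-curvature in conformal and CR geometries, *Math. Res. Lett.* 10 (2003).

[FR] A. Fardoun, R. Regbaoui, Q-curvature flow for GJMS operators with non-trivial kernel, arXiv:1203.3035.

[GH] C. R. Graham, K. Hirachi, The ambient obstruction tensor and Q-curvature, *IRMA Lect. Math. Theor. Phys.* 8 (2005).

[GJMS] C. R. Graham, R. Jenne, L. Mason, G. Sparling, Conformally invariant powers of the Laplacian I, *J. London Math. Soc.* 46 (1992).

[GL] A. R. Gover, F. Leitner, A sub-product construction of Poincaré–Einstein metrics, *Internat. J. Math.* 20 (2009).

[GM] M. Gursky, A. Malchiodi, A strong maximum principle for the Paneitz operator and a non-local flow for the Q-curvature, *J. Eur. Math. Soc.* 17 (2015).

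[Go] A. R. Gover, Q curvature prescription; forbidden functions and the GJMS null space, arXiv:0810.5604.

[GZ] C. R. Graham, M. Zworski, Scattering matrix in conformal geometry, *Invent. Math.* 152 (2003).

[H] F. Hang, A remark on the fourth order Q curvature on manifolds with dimension at least 5, arXiv:2608.30073.

[HY] F. Hang, P. Yang, Q curvature on a class of manifolds with dimension at least 5, *Comm. Pure Appl. Math.* 69 (2016).

[J] T. Jørgensen, Compact 3-manifolds of constant negative curvature fibering over the circle, *Ann. of Math.* 106 (1977).

[Lo] J. Lohkamp, Scalar curvature and hammocks, *Math. Ann.* 313 (1999).

[Ma] A. Malchiodi, Conformal metrics with constant Q-curvature, *SIGMA* 3 (2007), 120.

[Mat] Y. Matsumoto, A GJMS construction for 2-tensors and the second variation of the total Q-curvature, arXiv:1202.3227.

[Maz] S. Mazumdar, GJMS-type operators on a compact Riemannian manifold: best constants and Coron-type solutions, *J. Differential Equations* 261 (2016).

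[MN] S. Mazumdar, C. B. Ndiaye, Barycenter technique for the higher order Q-curvature equation, arXiv:2603.06249.

[MØ] N. M. Møller, B. Ørsted, Rigidity of conformal functionals on spheres, arXiv:0902.4067.

[N] C. B. Ndiaye, Constant Q-curvature metrics in arbitrary dimension, *J. Funct. Anal.* 251 (2007).
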